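\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\Sb}{\overline{S}}
\newcommand{\DF}{\operatorname{DF}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

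\title[Forced collapse of almost $\textrm{csc}$K metrics]{Forced collapse of almost $\textrm{csc}$K metrics\\ on K-semistable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the scalar curvature equation of the momentum construction survives, as an inequality, for K\"ahler metrics with no symmetry. Our main application concerns a question of Tian and Zhang, who asked whether metrics of almost constant scalar curvature on a K-semistable manifold can collapse. In every dimension $n\geq 2$ we construct K-semistable polarised manifolds, with finite automorphism group, on which such sequences exist and \emph{all} of them collapse a prescribed fraction of the volume, as close to $1$ as we wish. This applies to Chen's continuity path and to all global solutions of the Calabi flow. We also obtain a general algebraic obstruction to non-collapsing, and a sharp isoperimetric comparison under a lower bound on the scalar curvature.
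\end{abstract}

\maketitle

\section{Background and main results}

\subsection{Almost cscK metrics}
Let $X$ be a projective manifold of dimension $n\geq 2$, with an ample $\Q$-line bundle $L$ of volume $V=L^n$. We set $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. A K\"ahler form $\omega\in c_1(L)$ determines a probability measure $\mu=\omega^n/V$, a Ricci form $\Ric(\omega)=-dd^c\log\omega^n$ and a scalar curvature $S=\tr_\omega\Ric(\omega)$, whose average $\Sb$ depends only on $(X,L)$. Riemannian notions refer to the metric $4\pi\,\omega(\cdot,J\cdot)$, whose scalar curvature is $S$. If $\omega=\frac{\sqrt{-1}}{2\pi}g_{j\bar k}dz^j\wedge d\bar z^k$, then $|\nabla f|^2=g^{j\bar k}f_jf_{\bar k}$ for real $f$.

We say that a sequence $\omega_i\in c_1(L)$ has \emph{almost constant scalar curvature}, or is \emph{almost cscK}, if $\delta(\omega_i)\to0$, where
\begin{equation*}
\delta(\omega)=\int_X|S-\Sb|\,d\mu .
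\end{equation*}
This includes the sequences for which $S\to\Sb$ uniformly or in $L^2$.

A K-semistable Fano manifold carries almost K\"ahler-Einstein metrics which converge to a singular K\"ahler-Einstein space of the same volume. Tian and Zhang \cite{TZ} recently examined what remains of this picture for other polarisations. On a fivefold introduced by J.~Liu they found an almost cscK sequence which splits into two complete cscK manifolds with cusps. They then asked (\cite{TZ}, Question 6.3 and the accompanying discussion) under which hypotheses a K-semistable manifold has an almost cscK sequence whose limits are finitely many complete cscK manifolds of finite volume, and whether collapsing can occur along an almost cscK sequence, or along a canonical path such as the Calabi flow.

Since no bound on the Ricci curvature is available, we measure collapse by local Sobolev constants. For $r,C>0$ let $X_{r,C}(\omega)$ be the closed set of points $p$ such that
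\begin{equation}\label{sobolev}
\Big(\int_X|f|^{\frac{2n}{n-1}}d\mu\Big)^{\frac{n-1}{n}}\leq C\int_X\big(|\nabla f|^2+f^2\big)d\mu
\end{equation}
for all Lipschitz $f$ with compact support in the ball $B(p,r)$. The \emph{collapsed fraction} of a sequence $\omega_i$ is
\begin{equation*}
\kappa=1-\sup_{r,C}\,\limsup_{i\to\infty}\,\mu_i\big(X_{r,C}(\omega_i)\big).
\end{equation*}

\begin{rmk}\label{meaningRmk}
The number $\kappa$ controls the two usual meanings of collapse.

First, let $Y$ be a Riemannian $2n$-manifold, possibly incomplete or disconnected. Suppose that, along a subsequence, each relatively compact open subset of $Y$ embeds in $(X,\omega_i)$ so that the pulled back metrics converge in $C^0$ to the metric of $Y$. The images of a compact subset of $Y$ then lie in $X_{r,C}(\omega_i)$, for suitable $r,C$ and large $i$. Hence
\begin{equation*}
\Vol(Y)\leq(1-\kappa)\Vol(X).
\end{equation*}

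Second, a lower bound on the Ricci curvature and on the volume of a ball implies \eqref{sobolev} on a smaller concentric ball. So for fixed $r,v>0$ the points $p$ with Ricci curvature at least $-r^{-2}$ on $B(p,r)$ and $\Vol B(p,r)\geq v$ have $\mu_i$-measure at most $1-\kappa+o(1)$.
\end{rmk}

\subsection{Forced collapse}
Our main result is that collapse occurs, and that on some manifolds no choice of sequence avoids it. Write $0=\Lambda_0<\Lambda_1\leq\Lambda_2\leq\cdots$ for the eigenvalues of the Laplacian on functions.

\begin{thm}\label{MainThm}
Fix $n\geq2$ and $0<\theta<1$. There is an $n$-dimensional polarised manifold $(X,L)$, with no nonzero holomorphic vector fields, such that:
\begin{enumerate}[(i)]
\item $(X,L)$ is K-semistable, and $c_1(L)$ contains K\"ahler forms for which $\sup_X|S-\Sb|$ is arbitrarily small;
\item every almost cscK sequence in $c_1(L)$ has collapsed fraction $\kappa\geq\theta$;
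\item there is a constant $C$ such that $\Lambda_j(\omega)\leq Cj^2\,\delta(\omega)$ for all K\"ahler forms $\omega\in c_1(L)$ and all $j\geq1$.
\end{enumerate}
When $n=2$ the surface $X$ is rational.
\end{thm}

Theorem \ref{MainThm} is proved in Section \ref{SurfaceSec}. By Remark \ref{meaningRmk}, the smooth limits of any almost cscK sequence on $X$ together carry at most a fraction $1-\theta$ of the volume.

The closest earlier work concerns torus invariant metrics. Donaldson discussed how these might collapse (\cite{Don09}, Section 6). Sz\'ekelyhidi decomposed semistable polygons into stable pieces and parallelograms, and predicted that the Calabi flow collapses a circle fibration on the latter \cite{SzThesis,SzToric}. Tian and Zhang (\cite{TZ}, Section 4) found a K-semistable toric surface on which Donaldson's linear functional vanishes on a smooth, non-affine convex function, so that the K-energy is unbounded below. On such a surface the identity \eqref{parts} below forces \emph{invariant} almost cscK metrics to degenerate. That identity gives no information about other metrics, and the manifolds of Theorem \ref{MainThm} have no continuous symmetry at all.

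\subsection{Canonical paths}
Given a K\"ahler form $\chi\in c_1(L)$, Chen's continuity path \cite{Chen} is the family of equations
\begin{equation}\label{path}
s\,(S(\omega_s)-\Sb)=(1-s)(\tr_{\omega_s}\chi-n),\qquad \omega_s\in c_1(L).
\end{equation}
The Calabi flow \cite{Calabi} is the evolution equation $\partial_t\omega_t=dd^cS(\omega_t)$.

\begin{thm}\label{PathThm}
Let $(X,L)$ be as in Theorem \ref{MainThm}. For every $\chi$, equation \eqref{path} is solvable for all $0<s<1$, and $\kappa\geq\theta$ along any sequence $s_i\to1$. For every solution of the Calabi flow in $c_1(L)$ defined on $[0,\infty)$ we have $\kappa\geq\theta$ along any sequence $t_i\to\infty$.
\end{thm}

Theorem \ref{PathThm} is proved in Section \ref{PathSec}. Long time existence of the Calabi flow on surfaces is the subject of the recent preprint \cite{Flow}, which we do not use.

\subsection{Momentum profiles without symmetry}
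In the momentum construction (see e.g.\ \cite{HS}) a circle invariant metric is described by its moment map $\psi$ and by the profile $|\nabla\psi|^2$, regarded as a function of $\psi$. The distribution of $\psi$ is fixed by cohomology, and the profile is recovered from the scalar curvature by integrating twice. We extend these two facts to arbitrary metrics.

Let $(\cX,\cL)$ be an ample test configuration for $(X,L)$; we follow the conventions of \cite{BHJ}. For divisible $k$ let $w_{k,1},\dots,w_{k,N_k}$ be the weights of the action on $H^0(\cX_0,k\cL_0)$. The numbers $w_{k,i}/k$ are distributed, in the limit, according to the Duistermaat-Heckman probability measure $\nu$. For $\lambda\in\Q$ we define $\DF(\lambda)$ by the expansion, for large divisible $k$,
\begin{equation}\label{DFdef}
\frac{1}{kN_k}\sum_i(\lambda k-w_{k,i})_+=\int_\R(\lambda-x)_+\,d\nu(x)+\frac{\DF(\lambda)}{2k}+O(k^{-2}).
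\end{equation}
As we shall see, this is the Donaldson-Futaki invariant of a test configuration obtained by truncating the weights at $\lambda$.

Each K\"ahler form $\omega\in c_1(L)$ is the initial point of a geodesic ray $\omega+dd^c\varphi_t$ attached to $(\cX,\cL)$. Our substitute for the moment map is the Lipschitz function
\begin{equation*}
\psi=\dot\varphi_0 .
\end{equation*}
Hisamoto \cite{His} showed that $\psi_*\mu=\nu$, whatever the choice of $\omega$.

\begin{thm}\label{MomentumThm}
Let $F$ be a continuous function on a bounded open interval $I$, with $\DF(\lambda)\leq F(\lambda)$ for all $\lambda\in I\cap\Q$. Then for every K\"ahler form $\omega\in c_1(L)$, and every continuous $\rho\geq0$ with compact support in $I$, we have
\begin{equation}\label{momentum}
\int_X\rho(\psi)|\nabla\psi|^2d\mu\leq\int_I\rho(\lambda)\Big(F(\lambda)-\int_X(S-\Sb)(\lambda-\psi)_+\,d\mu\Big)d\lambda .
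\end{equation}
\end{thm}

Theorem \ref{MomentumThm} is proved in Section \ref{MomentumSec}. It is sharp: for a toric metric, a product toric test configuration and $F=\DF$, equality holds by \eqref{parts}. The proof uses the convexity of the K-energy \cite{BB,BDL} and the Legendre transform of geodesic rays, as developed by Ross and Witt Nystr\"om \cite{RWN}. Related bounds for particular weights were known: see Inoue's work on Perelman's entropy \cite{Inoue}, and that of Lahdili, Legendre and Scarpa on the Einstein-Hilbert functional \cite{LLS}. What we need from \eqref{momentum} is that it is local in $\lambda$. This gives a general obstruction.

\begin{thm}\label{LossThm}
Let $(X,L)$ be any polarised manifold of dimension $n\geq2$. Suppose that there are a test configuration and a bounded open interval $I$, containing no atom of $\nu$, such that $\DF(\lambda)=0$ for all $\lambda\in I\cap\Q$. Then every almost cscK sequence in $c_1(L)$ has $\kappa\geq\nu(I)$.
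\end{thm}

Theorem \ref{LossThm} is proved in Section \ref{LossSec}. Thus limits of full volume, in the first question of Tian and Zhang, can exist only if there is no such interval with $\nu(I)>0$. We do not claim that this necessary condition is sufficient.

\subsection{Isoperimetric comparison}
Only a lower bound on $S$ is needed to estimate the right hand side of \eqref{momentum}. Let $\epsilon(L,p)$ denote the Seshadri constant of $L$ at $p\in X$.

\begin{cor}\label{IsoCor}
Suppose that $\omega\in c_1(L)$ satisfies $S\geq S_0$, for some $S_0\in\R$. For each $0<\lambda<\epsilon(L,p)$ there is an open subset of $X$, of volume $(4\pi\lambda)^n/n!$, whose perimeter is at most that of a geodesic ball of the same volume in the simply connected complex space form of scalar curvature $S_0$.
\end{cor}

This is proved at the end of Section \ref{MomentumSec}.\\

\noindent\textbf{Plan of the paper.} Section \ref{RaySec} describes the geodesic ray of a truncated test configuration, and finds an open set on which its volume form vanishes. In Section \ref{MomentumSec} we bound the size of this set by the K-energy, which gives the momentum inequality. Section \ref{LossSec} turns the inequality into loss of volume. In Section \ref{PolygonSec} we construct semistable polygons containing a long rectangle, and in Section \ref{SurfaceSec} we deform the corresponding toric surfaces so as to remove their vector fields. Section \ref{PathSec} treats the continuity path and the Calabi flow.

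\section{Truncated geodesic rays}\label{RaySec}

Fix $\omega\in c_1(L)$ and a Hermitian metric $|\cdot|$ on $L$ with curvature $\omega$. For a continuous $\omega$-psh function $v$ put $\omega_v=\omega+dd^cv$ and
\begin{align*}
E(v)&=\frac1{(n+1)V}\sum_{j=0}^n\int_Xv\,\omega_v^j\wedge\omega^{n-j},\\
\cJ(v)&=\Sb\,E(v)-\frac1V\sum_{j=0}^{n-1}\int_Xv\,\Ric(\omega)\wedge\omega_v^j\wedge\omega^{n-1-j}.
\end{align*}
The K-energy is $M(v)=\Ent(v)+\cJ(v)$, where $\Ent(v)\in[0,\infty]$ is the entropy of $\omega_v^n/V$ relative to $\mu$. We use the basic facts of pluripotential theory freely (see \cite{GZ}). In particular mixed Monge-Amp\`ere measures converge weakly when the potentials converge uniformly, so $E$ and $\cJ$ are continuous for uniform convergence.

By a \emph{geodesic ray} we mean a continuous function $\varphi_t(x)$ on $X\times[0,\infty)$, with $\varphi_0=0$, such that $\Phi(x,\zeta)=\varphi_{\zeta+\bar\zeta}(x)$ is $\omega$-psh on $X\times\{\re\zeta>0\}$ and $(\omega+dd^c\Phi)^{n+1}=0$. Such a function is convex in $t$. By the comparison principle, two geodesic rays with bounded difference coincide.

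Ample test configurations correspond to finitely generated $\Z$-filtrations $\cF$ of the spaces $R_k=H^0(X,kL)$, for divisible $k$ (\cite{BHJ}, Section 2). Take a basis $s_1,\dots,s_N$ of $R_k$ adapted to $\cF$, with weights $w_1,\dots,w_N$. If $k$ is sufficiently divisible, then for all $d$ the space $\cF^jR_{kd}$ is spanned by the monomials $s^\alpha$ with $|\alpha|=d$ and $\alpha\cdot w\geq j$. We need two known results.

\begin{enumerate}[(A)]
\item There is a geodesic ray, of class $C^{1,1}$ on $X\times[0,T]$ for each $T$, such that for every sufficiently divisible $k$ we have, uniformly on $X\times[0,\infty)$,
\begin{equation}\label{asymptotic}
\varphi_t=\frac1k\max_i\big(\log|s_i|^2+tw_i\big)+O(1).
\end{equation}
Existence is due to Phong and Sturm \cite{PS}, and this regularity to Chu, Tosatti and Weinkove \cite{CTW}.
\item Along this ray
\begin{equation*}
E(\varphi_t)=t\int_\R x\,d\nu(x),\qquad M(\varphi_t)\leq t\,\DF(\cX,\cL).
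\end{equation*}
Indeed $E$ is affine, with the stated slope \cite{BHJ2,His}, while $M$ is convex \cite{BB,BDL}. The slope of $M$ at infinity is at most the non-Archimedean K-energy (\cite{Xia}, Proposition 5.1), which is at most the Donaldson-Futaki invariant \cite{BHJ}.
\end{enumerate}

For $\lambda\in\Q$ define $\cF_\lambda^jR_k$ to be $\cF^jR_k$ if $j\leq\lambda k$, and $0$ otherwise. The Rees algebra of $\cF_\lambda$ is the part of the bigraded Rees algebra of $\cF$ lying over a rational half-plane, so it is finitely generated by Gordan's lemma. Thus $\cF_\lambda$ comes from a test configuration, with weights $\min(w_{k,i},\lambda k)$ for divisible $k$. Since $\min(w,\lambda k)=\lambda k-(\lambda k-w)_+$, the expansion \eqref{DFdef} exists and $\DF(\lambda)$ is its Donaldson-Futaki invariant.

For any real $\lambda$ we set
\begin{equation}\label{truncation}
\varphi^\lambda_t=\min_{0\leq r\leq t}\big(\varphi_r+\lambda(t-r)\big)=\int_0^t\min(\dot\varphi_r,\lambda)\,dr,
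\end{equation}
where the second equality follows from convexity in $r$. We also write
\begin{equation*}
u_\lambda=\inf_{r\geq0}(\varphi_r-\lambda r).
\end{equation*}
By convexity again, $\varphi^\lambda_t=\varphi_t$ where $\dot\varphi_t\leq\lambda$, and $\varphi^\lambda_t=u_\lambda+\lambda t$ where $\dot\varphi_t>\lambda$.

\begin{lem}\label{RayLem}
The function $\varphi^\lambda$ is a geodesic ray. For rational $\lambda$ it is the ray attached to $\cF_\lambda$.
\end{lem}

\begin{proof}
The function $\Phi(x,\zeta')+2\lambda\re(\zeta-\zeta')$ is $\omega$-psh on $X\times\{0<\re\zeta'<\re\zeta\}$ and does not depend on $\im\zeta'$. By Kiselman's minimum principle \cite{Kis}, its infimum $\Phi^\lambda$ over $\zeta'$ is $\omega$-psh. On the open set $\{\dot\varphi_t>\lambda\}$ the current $\omega+dd^c\Phi^\lambda$ is locally pulled back from $X$, so its $(n+1)$-st power vanishes. The complement is contained in $\{\Phi^\lambda=\Phi\}$. Since $\Phi=\max(\Phi^\lambda,\Phi)$, Demailly's inequality for the Monge-Amp\`ere measure of a maximum gives
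\begin{equation*}
\mathbf 1_{\{\Phi^\lambda=\Phi\}}(\omega+dd^c\Phi^\lambda)^{n+1}\leq(\omega+dd^c\Phi)^{n+1}=0 .
\end{equation*}
This proves the first claim.

Now let $\lambda\in\Q$. Put $a_i=k^{-1}\log|s_i|^2$, $b_i=w_i/k$, and let $\Delta\subset\R^N$ be the simplex of probability vectors. By \eqref{asymptotic} and the minimax theorem, $\varphi^\lambda_t$ differs by a bounded amount from
\begin{equation*}
\min_{0\leq r\leq t}\,\max_{\xi\in\Delta}\big(\xi\cdot a+r\,\xi\cdot b+\lambda(t-r)\big)=\max_{\xi\in\Delta}\big(\xi\cdot a+t\min(\xi\cdot b,\lambda)\big).
\end{equation*}
(At a point where some $s_i$ vanish, we restrict to the corresponding face of $\Delta$.) The last maximum is attained at a vertex of one of the two rational polytopes $\Delta\cap\{\xi\cdot b\leq\lambda\}$, $\Delta\cap\{\xi\cdot b\geq\lambda\}$. So for sufficiently divisible $d$ it equals
\begin{equation*}
\frac1{kd}\max_{|\alpha|=d}\big(\log|s^\alpha|^2+t\min(\alpha\cdot w,\lambda kd)\big).
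\end{equation*}
The monomials with $\min(\alpha\cdot w,\lambda kd)\geq j$ span $\cF^j_\lambda R_{kd}$. Hence, for $t\geq 0$, this expression differs by a bounded amount from the right hand side of \eqref{asymptotic} for $\cF_\lambda$. The two rays therefore coincide.
\end{proof}

The next observation drives the whole argument: truncation leaves an open set without volume. Define
\begin{equation*}
U^\lambda_t=\{x\in X:\ \psi(x)<\lambda<\dot\varphi_t(x)\}.
\end{equation*}

\begin{lem}\label{NeckLem}
The measure $(\omega+dd^c\varphi^\lambda_t)^n$ vanishes on $U^\lambda_t$. Consequently
\begin{equation*}
\Ent(\varphi^\lambda_t)\geq\mu(U^\lambda_t).
\end{equation*}
\end{lem}

\begin{proof}
On $U_t^\lambda$ we have $\varphi_t^\lambda=u_\lambda+\lambda t$. Fix $x_0\in U^\lambda_t$ and a local potential $f$ for $\omega$ near $x_0$. The convex function $r\mapsto\varphi_r(x_0)-\lambda r$ has negative derivative at $0$ and positive derivative at $t$. So its minimum $u_\lambda(x_0)$ is strictly smaller than its values at $0$ and $t$. By continuity there is a coordinate ball $B\subset U^\lambda_t$ about $x_0$ with
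\begin{equation}\label{gap}
\sup_B\,(f+u_\lambda)\leq\inf_B\,(f+\varphi_r-\lambda r)\qquad\text{for }r=0\text{ and }r=t .
\end{equation}
Let $B'\Subset B$ be open. Let $v$ be psh on $B'$ and upper semicontinuous on its closure, with $v\leq f+u_\lambda$ on $\partial B'$. Regard $f+\varphi_r-\lambda r$ as a function on the product of $B'$ with the annulus $\{0<r<t\}$, where $r=-\log|\tau|^2$. It is psh with vanishing Monge-Amp\`ere measure. By \eqref{gap} and the definition of $u_\lambda$ it dominates $v$ on the boundary of this product, hence everywhere. Minimising over $r$ gives $v\leq f+u_\lambda$ on $B'$. Thus $f+u_\lambda$ is a maximal psh function on $B$, and its Monge-Amp\`ere measure vanishes.

By Jensen's inequality, a probability measure carried by $X\setminus U^\lambda_t$ has entropy at least $-\log(1-\mu(U^\lambda_t))\geq\mu(U^\lambda_t)$.
\end{proof}

\section{The momentum inequality}\label{MomentumSec}

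In this section we prove Theorem \ref{MomentumThm}, by estimating $\mu(U^\lambda_t)$ from both sides as $t\to0$. The metric $\omega$ is fixed throughout, so none of the limits has to be uniform in $\omega$.

\begin{lem}\label{EnergyLem}
We have $\psi_*\mu=\nu$. Moreover $t^{-1}\cJ(\varphi^\lambda_t)$ is bounded for $0<t\leq 1$, $\lambda\in I$, and
\begin{equation*}
\lim_{t\to0}t^{-1}\cJ(\varphi^\lambda_t)=\int_X(S-\Sb)(\lambda-\psi)_+\,d\mu .
\end{equation*}
\end{lem}

\begin{proof}
By \eqref{truncation} the functions $\varphi^\lambda_t/t$ are uniformly bounded in this range, and converge uniformly to $\min(\psi,\lambda)$. The mixed measures in the definitions of $E$ and $\cJ$ have bounded total variation, since $\Ric(\omega)$ lies between two multiples of $\omega$. They converge weakly to $\omega^n$, respectively to $\Ric(\omega)\wedge\omega^{n-1}=\frac1nS\omega^n$. Therefore
\begin{equation*}
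\frac{E(\varphi^\lambda_t)}{t}\to\int_X\min(\psi,\lambda)\,d\mu,\qquad
\frac{\cJ(\varphi^\lambda_t)}{t}\to-\int_X(S-\Sb)\min(\psi,\lambda)\,d\mu .
\end{equation*}
The second limit is the stated one, because $S-\Sb$ has mean zero. By Lemma \ref{RayLem} and (B), the first limit equals $\int\min(x,\lambda)\,d\nu(x)$ for all rational $\lambda$. These integrals determine a compactly supported probability measure, so we recover Hisamoto's identity $\psi_*\mu=\nu$.
\end{proof}

\begin{lem}\label{GradientLem}
For continuous $\rho\geq0$ with compact support we have
\begin{equation*}
\liminf_{t\to0}\frac1t\int_\R\rho(\lambda)\,\mu(U^\lambda_t)\,d\lambda\geq\int_X\rho(\psi)|\nabla\psi|^2d\mu .
\end{equation*}
\end{lem}

\begin{proof}
Let $\Theta$ be a primitive of $\rho$. The function $\dot\varphi$ is locally Lipschitz and nondecreasing in time, so Fubini's theorem gives
\begin{equation}\label{fubini}
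\int_\R\rho(\lambda)\mu(U^\lambda_t)d\lambda=\int_X\big(\Theta(\dot\varphi_t)-\Theta(\psi)\big)d\mu=\int_0^t\!\!\int_X\rho(\dot\varphi_r)\ddot\varphi_r\,d\mu\,dr .
\end{equation}
Let $W$ be a smooth $(1,0)$ vector field on $X$. Evaluating the semipositive form $\omega+dd^c\Phi$ on $\partial_\zeta-W$, we find that almost everywhere
\begin{equation*}
\ddot\varphi_r\geq2\re(W\dot\varphi_r)-\big(g_{j\bar k}+(\varphi_r)_{j\bar k}\big)W^j\overline{W^k}.
\end{equation*}
As $r\to0$, the functions $\rho(\dot\varphi_r)$ converge uniformly to $\rho(\psi)$. The derivatives $W\dot\varphi_r$ and $(\varphi_r)_{j\bar k}$ are uniformly bounded, and converge as distributions to $W\psi$ and $0$. So they converge weakly in $L^2$. It follows from \eqref{fubini} that the lower limit in the statement is at least
\begin{equation*}
\int_X\rho(\psi)\big(2\re(W\psi)-g_{j\bar k}W^j\overline{W^k}\big)d\mu .
\end{equation*}
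We conclude by letting $W^j$ tend to $g^{j\bar k}\psi_{\bar k}$ in $L^2$.
\end{proof}

We can now prove Theorem \ref{MomentumThm}. For $\lambda\in I\cap\Q$, Lemmas \ref{RayLem}, \ref{NeckLem} and (B) give
\begin{equation}\label{neckBound}
\mu(U^\lambda_t)\leq M(\varphi^\lambda_t)-\cJ(\varphi^\lambda_t)\leq tF(\lambda)-\cJ(\varphi^\lambda_t).
\end{equation}
For fixed $t$, the last expression is continuous in $\lambda$, because $|\varphi^\lambda_t-\varphi^{\lambda'}_t|\leq t|\lambda-\lambda'|$. The first is lower semicontinuous in $\lambda$ by Fatou's lemma, because $U^\lambda_t$ is defined by strict inequalities. So the inequality between the outer terms of \eqref{neckBound} holds for all $\lambda\in I$. Multiply it by $\rho(\lambda)/t$, integrate over $I$ and let $t\to0$. Lemmas \ref{EnergyLem}, \ref{GradientLem} and dominated convergence yield \eqref{momentum}. This completes the proof of Theorem \ref{MomentumThm}.

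\begin{proof}[Proof of Corollary \ref{IsoCor}]
Fix a rational $0<c<\epsilon(L,p)$, and consider the deformation to the normal cone of $p$ with parameter $c$ \cite{RT}. After a shift, the weight of a section of $kL$ is the minimum of $ck$ and its order of vanishing at $p$. For large divisible $k$ the sections of $kL$ generate the jets of order $ck$ at $p$, so each weight $0\leq j<ck$ has multiplicity $\binom{j+n-1}{n-1}$. Hence for rational $0<\lambda<c$
\begin{equation*}
\sum_i(\lambda k-w_{k,i})_+=\binom{\lambda k+n}{n+1}.
\end{equation*}
Since $N_k=\frac{Vk^n}{n!}\big(1+\frac{\Sb}{2k}+O(k^{-2})\big)$, we obtain
\begin{equation*}
\int_\R(\lambda-x)_+d\nu=\frac{\lambda^{n+1}}{(n+1)V},\qquad \DF(\lambda)=\frac1V\Big(n\lambda^n-\frac{\Sb\lambda^{n+1}}{n+1}\Big).
\end{equation*}
In particular $\Omega_\lambda=\{\psi<\lambda\}$ has volume $v(\lambda)=(4\pi\lambda)^n/n!$. Using $S\geq S_0$, Theorem \ref{MomentumThm} on $I=(0,c)$ gives
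\begin{equation*}
\int_X\rho(\psi)|\nabla\psi|^2d\!\Vol\leq\int_I\rho\,\phi\,v'\,d\lambda,\qquad\phi(\lambda)=\lambda-\frac{S_0\lambda^2}{n(n+1)} .
\end{equation*}
This forces $\phi\geq0$, and so $\phi>0$, on $I$. The function $\phi$ is the momentum profile of the space form, in which the ball of volume $v(\lambda)$ has perimeter $v'(\lambda)\sqrt{\phi(\lambda)}$. By the coarea formula,
\begin{equation*}
\int_I\rho\Per(\Omega_\lambda)\,d\lambda\leq\frac12\int_X\rho(\psi)\Big(\frac{|\nabla\psi|^2}{\sqrt{\phi(\psi)}}+\sqrt{\phi(\psi)}\Big)d\!\Vol\leq\int_I\rho\,v'\sqrt\phi\,d\lambda .
\end{equation*}
So $\Per(\Omega_\lambda)\leq v'\sqrt\phi$ for almost all $\lambda\in I$, and then for all $\lambda\in I$ by lower semicontinuity of the perimeter.
\end{proof}

\section{Loss of volume}\label{LossSec}

We turn to Theorem \ref{LossThm}. Let $D$ be the length of an interval containing $I$ and the support of $\nu$. For $b\in C^1_c(I)$ we apply Theorem \ref{MomentumThm} with $F=0$ and $\rho=(b')^2$. This gives, for every $\omega\in c_1(L)$,
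\begin{equation}\label{testFunctions}
\int_X|\nabla b(\psi)|^2d\mu\leq D\,\delta(\omega)\int_I(b')^2d\lambda,\qquad\int_Xb(\psi)^2d\mu=\int_Ib^2d\nu .
\end{equation}

Let $\omega_i$ be an almost cscK sequence, with associated functions $\psi_i$. Fix $C$ and $r$; we may assume $r\leq1$. If $p\in X_{r,C}(\omega_i)$ and $s<r$, then \eqref{sobolev} applied to $(s-d(p,\cdot))_+$ gives
\begin{equation*}
\tfrac14 s^2\,\mu_i\big(B(p,s/2)\big)^{\frac{n-1}{n}}\leq2C\,\mu_i\big(B(p,s)\big).
\end{equation*}
Iterating this in the usual way, we find $\mu_i(B(p,s))\geq c(n,C)s^{2n}$. So a maximal $r/2$-separated subset of $X_{r,C}(\omega_i)$ has at most $N$ elements, with $N$ independent of $i$. The balls of radius $r/2$ about its points cover $X_{r,C}(\omega_i)$.

Fix $\varepsilon>0$. Since $\nu$ has no atoms in $I$, there are finitely many disjoint open intervals $I_j\subset I$ with $\nu(I_j)\leq\varepsilon$, and compact intervals $J_j\subset I_j$ whose union $J$ satisfies $\nu(J)\geq\nu(I)-\varepsilon$. Choose $b_j\in C_c^1(I_j)$, with values in $[0,1]$, equal to $1$ on $J_j$. These choices do not depend on $i$.

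Let $B(p,r/2)$ be a ball of our cover. Let $\eta$ be a $4/r$-Lipschitz function with values in $[0,1]$, equal to $1$ on this ball and with compact support in $B(p,r)$. The function $f_j=\eta\,b_j(\psi_i)$ vanishes outside a set of measure $\nu(I_j)\leq\varepsilon$. By H\"older's inequality and \eqref{sobolev},
\begin{equation*}
\int_Xf_j^2\,d\mu_i\leq C\varepsilon^{1/n}\int_X\Big(\big(1+32r^{-2}\big)b_j(\psi_i)^2+2|\nabla b_j(\psi_i)|^2\Big)d\mu_i .
\end{equation*}
The gradient terms tend to zero by \eqref{testFunctions}, and $\sum_jb_j^2\leq1$. Summing over $j$ and over the cover, we get
\begin{equation*}
\limsup_{i\to\infty}\mu_i\big(X_{r,C}(\omega_i)\cap\psi_i^{-1}(J)\big)\leq NC\big(1+32r^{-2}\big)\varepsilon^{1/n}.
\end{equation*}
The complement of $\psi_i^{-1}(J)$ has measure at most $1-\nu(I)+\varepsilon$. Letting $\varepsilon\to0$ shows that $\limsup_i\mu_i(X_{r,C}(\omega_i))\leq1-\nu(I)$. This completes the proof of Theorem \ref{LossThm}.

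\begin{cor}\label{EigenCor}
In the setting of Theorem \ref{LossThm}, suppose that $\nu\geq c\,d\lambda$ on $I$, with $c>0$. Then for all $\omega\in c_1(L)$ and $j\geq1$,
\begin{equation*}
\Lambda_j(\omega)\leq\frac{D\pi^2(j+1)^2}{c\,|I|^2}\,\delta(\omega).
\end{equation*}
\end{cor}

\begin{proof}
Combine \eqref{testFunctions} with the min-max principle, using $C^1_c$ approximations to the first $j+1$ Dirichlet eigenfunctions of $I$.
\end{proof}

\section{A semistable polygon}\label{PolygonSec}

Let $P\subset\R^2$ be a Delzant polygon, with lattice boundary measure $\sigma$. For a smooth function $A$ on $P$, Donaldson's functional is
\begin{equation*}
\cD_A(h)=\int_{\partial P}h\,d\sigma-\int_PA\,h\,dx\,dy .
\end{equation*}
If $A$ is the scalar curvature of the toric metric with symplectic potential $u$, then for smooth $h$ we have \cite{Don02}
\begin{equation}\label{parts}
\cD_A(h)=\int_Pu^{ij}h_{ij}\,dx\,dy .
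\end{equation}

\begin{prop}\label{PolygonProp}
There is a rational $0<a<1$ with the following property. For every rational $T>0$ there is a Delzant polygon $P$ with rational vertices, obtained from $[-T-a,T+a]\times[-1,1]$ by successively cutting corners, such that:
\begin{enumerate}[(i)]
\item $P$ is symmetric in both axes and contains $[-T,T]\times[-1,1]$;
\item $\cD_1(h)\geq0$ for all continuous convex functions $h$ on $P$;
\item $\cD_1((\lambda-x)_+)=0$ for all $\lambda\in[-T,T]$.
\end{enumerate}
\end{prop}

We will attach to each vertical side of $[-T,T]\times[-1,1]$ a copy of a cap
\begin{equation*}
Q=\{(x,y):\ 0\leq x\leq a,\ |y|\leq H(x)\}.
\end{equation*}
Recall that a cut of size $r$ at a vertex $v$, with primitive edge vectors $e_1,e_2$, removes the triangle with vertices $v$, $v+re_1$, $v+re_2$. It corresponds to a toric blowup. The upper half of $Q$ is obtained from $[0,a]\times[0,1]$ as follows, where edges are named by their outward normals.
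\begin{itemize}
\item A cut of size $a$ at the point $(a,1)$ creates the edge $(1,1)$.
\item For $i=1,\dots,5$, a cut of size $b_i$ between the edges $(1,1)$ and $(i,i-1)$ creates the edge $(i+1,i)$.
\item For $j=1,\dots,16$, a cut of size $c_j$ between the edges $(j+1,1)$ and $(1,0)$ creates the edge $(j+2,1)$.
\end{itemize}
From left to right the edges are
\begin{equation}\label{normals}
(1,1),\,(6,5),\,(5,4),\,(4,3),\,(3,2),\,(2,1),\,(3,1),\dots,(18,1),\,(1,0).
\end{equation}
They all have positive length precisely when
\begin{equation}\label{admissible}
\begin{gathered}
b_1>\dots>b_5>0,\qquad b_1-b_2>c_1>\dots>c_{16}>0,\\
\textstyle a>\sum_ib_i,\qquad H(a)=1-a-b_1-\sum_jc_j>0 .
\end{gathered}
\end{equation}
The contribution of the cap to $\cD_1$ is
\begin{equation*}
\cD_Q(h)=\int_{\partial Q\setminus\{x=0\}}h\,d\sigma-\int_Qh\,dx\,dy .
\end{equation*}
We set $m_0=\frac12\cD_Q(1)$ and $m_1=\frac12\cD_Q(a-x)$.

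\begin{lem}\label{BalanceLem}
There are rational numbers $a,b_i,c_j$ satisfying \eqref{admissible}, with $b_1+\sum_jc_j<1/5$, for which $m_0=m_1=0$.
\end{lem}

\begin{proof}
Let $f$ be affine, with derivatives $\alpha,\beta$ along $e_1,e_2$. A cut of size $r$ at $v$ changes the difference between the boundary and interior integrals of $f$ by
\begin{equation*}
-rf(v)+\frac{r^2}2\Big(f(v)+\frac{r(\alpha+\beta)}3\Big).
\end{equation*}
Before any cut, $m_0=1$ and $m_1=0$. For $f=a-x$, the cuts of sizes $a$ and $c_j$ have $f(v)=0$ and $\alpha+\beta=1$. The cut of size $b_i$ has $f(v)=b_1+\dots+b_{i-1}$ and $\alpha+\beta=2-i$. Therefore
\begin{align}
2m_0&=2+(a^2-2a)+\sum_i(b_i^2-2b_i)+\sum_j(c_j^2-2c_j),\label{m0}\\
6m_1&=a^3+\sum_jc_j^3+\sum_i\Big((2-i)b_i^3+3(b_i^2-2b_i)(b_1+\dots+b_{i-1})\Big).\label{m1}
\end{align}

Consider first the degenerate values $b_i=b$, $c_j=0$. The equations become
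\begin{equation}\label{degenerate}
(1-a)^2+5(1-b)^2-4=0,\qquad a^3+25b^3-60b^2=0 .
\end{equation}
For $0.107\leq b\leq0.108$ the first is solved by $a=1-\sqrt{4-5(1-b)^2}$, which lies in $(0.852,0.888)$. At $b=0.107$ we have $a>0.887$, and the left hand side of the second equation exceeds $0.04$. At $b=0.108$ we have $a<0.853$, and it is less than $-0.04$. So \eqref{degenerate} has a solution in this range, and it satisfies $a>5b$, $a+b<1$. The Jacobian determinant there is
\begin{equation*}
2(1-a)(120b-75b^2)+30a^2(1-b)>0 .
\end{equation*}

Next put $b_i=b+(5-i)\varepsilon$, and let the $c_j$ be the sixteen numbers
\begin{equation*}
p_k\pm t_{kl},\qquad k=1,2,\quad l=1,\dots,4,
\end{equation*}
in decreasing order, where $p_k=10k\varepsilon^2$ and $t_{kl}=l\varepsilon^2$. For small $\varepsilon>0$ the implicit function theorem provides $(a,b)$, close to the solution of \eqref{degenerate}, with $m_0=m_1=0$. All the required strict inequalities hold for this real solution.

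It remains to approximate it by rational solutions. We now let $a,b_i,p_k,t_{kl}$ vary freely. By \eqref{m0} and \eqref{m1}, the $t_{kl}$ enter only through $s_k=\sum_lt_{kl}^2$, and
\begin{equation*}
m_0=s_1+s_2+\cdots,\qquad m_1=p_1s_1+p_2s_2+\cdots,
\end{equation*}
where the dots denote rational polynomials in $a,b_i,p_k$. Replace $a,b_i,p_k$ by nearby rationals. Since $p_1\neq p_2$, the linear system $m_0=m_1=0$ has a rational solution $(s_1,s_2)$ close to the original one, and so positive. By Lagrange's four square theorem each sphere $\sum_lt_{kl}^2=s_k$ has a rational point. By stereographic projection its rational points are dense. So we can choose the $t_{kl}$ rational and close to their original values.
\end{proof}

Fix parameters as in Lemma \ref{BalanceLem}.

\begin{lem}\label{CapLem}
We have $\cD_Q(h)\geq0$ for all continuous convex functions $h$ on $Q$.
\end{lem}

\begin{proof}
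Let $q(x)$ be the second component of the normal \eqref{normals} to the edge above $x$, so that $d\sigma=dx/q$ on that edge. Define a $C^{1,1}$ function $G$ on $[0,a]$ by
\begin{equation*}
G''=\frac1q-H,\qquad G(0)=G'(0)=0 .
\end{equation*}
Then $G(a)=m_1=0$ and $G'(a)+H(a)=m_0=0$.

We claim that $G\geq0$. Over the first edge, say on $[0,x_1]$, we have $G=x^3/6$. On $[x_1,a]$ both $q$ and $H$ are nonincreasing, so $G''$ is nondecreasing. Hence there is $x_2\in[x_1,a]$ such that $G$ is concave on $[x_1,x_2]$ and convex on $[x_2,a]$. On the latter interval $G'\leq G'(a)<0$, so $G\geq G(a)=0$. On the former $G\geq0$ by concavity. This proves the claim.

Let $\gamma$ be the affine function with $\gamma(0)=1$ and $\gamma(a)=H(a)$. Since $H$ is concave and $H(x)\leq1-x$, we have
\begin{equation}\label{chord}
0\leq H-\gamma\leq1-a-H(a)=b_1+\sum_jc_j<\frac15\leq\frac1q .
\end{equation}
By approximation we may assume that $h$ is smooth. Put
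\begin{equation*}
h_\partial(x)=\frac{h(x,H(x))+h(x,-H(x))}2,\qquad h_\gamma(x)=\frac12\int_{-1}^1h(x,r\gamma(x))\,dr .
\end{equation*}
The function $h_\gamma$ is convex, because $\gamma$ is affine. The even part of $h(x,\cdot)$ is nondecreasing in $|y|$, so
\begin{equation*}
h_\gamma\leq h_\partial,\qquad\frac12\int_{-H}^Hh(x,y)\,dy\leq\gamma h_\gamma+(H-\gamma)h_\partial .
\end{equation*}
The vertical edge contributes $2H(a)h_\gamma(a)$ to $\cD_Q(h)$. Thus
\begin{align*}
\tfrac12\cD_Q(h)&\geq\int_0^a\Big(\frac1q-H+\gamma\Big)(h_\partial-h_\gamma)\,dx+\int_0^aG''h_\gamma\,dx-G'(a)h_\gamma(a)\\
&=\int_0^a\Big(\frac1q-H+\gamma\Big)(h_\partial-h_\gamma)\,dx+\int_0^aG\,h_\gamma''\,dx .
\end{align*}
Both integrals are nonnegative, by \eqref{chord} and the claim.
\end{proof}

Now let $P$ be the union of $[-T,T]\times[-1,1]$, the translate $Q+(T,0)$ and its mirror image. Property (i) of Proposition \ref{PolygonProp} is clear. The functional $\cD_1(h)$ is the sum of the two cap contributions and of
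\begin{equation*}
\int_{-T}^T\Big(h(x,1)+h(x,-1)-\int_{-1}^1h(x,y)\,dy\Big)dx .
\end{equation*}
All three terms are nonnegative for convex $h$, which gives (ii). If $|\lambda|\leq T$, then $(\lambda-x)_+$ is independent of $y$ and affine on each cap, so all three terms vanish. This completes the proof of Proposition \ref{PolygonProp}.

\section{Surfaces without vector fields}\label{SurfaceSec}

In this section we prove Theorem \ref{MainThm}. Choose a rational $T>0$ with $T/(T+1)\geq\theta$, and let $(X_0,L_0)$ be the polarised toric surface of the polygon $P$. Applying Proposition \ref{PolygonProp} (ii) to $\pm1$ shows that $\sigma(\partial P)=|P|$, so $\Sb=1$.

\begin{lem}\label{ToricLem}
The class $c_1(L_0)$ contains K\"ahler forms with $\sup|S-1|$ arbitrarily small.
\end{lem}

\begin{proof}
We use the following existence theorem of Chen, Li and Sheng (\cite{CLS}, Theorem 1.1, combined with \cite{Don02}, Proposition 5.2.2). Let $A>0$ be smooth on a Delzant polygon. Suppose that $\cD_A(h)\geq0$ for all piecewise linear convex $h$, with equality exactly when $h$ is affine. Then $A$ is the scalar curvature of a smooth toric metric with this moment polygon.

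Let $A_0$ be the scalar curvature of any toric metric in $c_1(L_0)$. By \eqref{parts} and approximation, $\cD_{A_0}$ vanishes on affine functions and is positive on all other piecewise linear convex functions. For small $\varepsilon>0$ the function $A=1-\varepsilon+\varepsilon A_0$ is positive, and $\cD_A=(1-\varepsilon)\cD_1+\varepsilon\cD_{A_0}$. By Proposition \ref{PolygonProp} (ii) the theorem applies to $A$.
\end{proof}

The surface $X_0$ is an iterated blowup of $\PP^1\times\PP^1$ over its four torus fixed points. Let $(z,w)$ be coordinates on $\PP^1\times\PP^1$, such that $x$ is the moment map for rotation of $z$. The sequence of blowups over a fixed point makes sense at any point of a surface equipped with an ordered pair of local coordinates, since each centre is a node of the total transform of the two axes. For $\tau\in\C$ we perform the same four sequences with the following data:
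\begin{equation*}
\begin{array}{c|cccc}
\text{point}&(0,0)&(\tau,\infty)&(\infty,0)&(\infty,\infty)\\ \hline
\text{coordinates}&(z-\tau w,\,w)&(z-\tau,\,w^{-1})&(z^{-1},\,w)&(z^{-1},\,w^{-1}).
\end{array}
\end{equation*}
This amounts to blowing up successive sections of $\PP^1\times\PP^1\times\C\to\C$. The result is a smooth projective family $\cX\to\C$ with central fibre $X_0$. The action $c\cdot(z,w,\tau)=(cz,w,c\tau)$ of $\C^*$ preserves all the axes, so it lifts to $\cX$.

The class $L_0$ is a rational combination of the two rulings and of the exceptional divisors. The same combination defines a $\C^*$-linearised $\Q$-line bundle $\cL$ on $\cX$. It is ample on the central fibre, hence on nearby fibres, and so on all fibres by equivariance. Thus $(\cX,\cL)$ is an ample test configuration for the rational surface
\begin{equation*}
(X,L)=(\cX_1,\cL_1).
\end{equation*}

\begin{lem}
The surface $X$ has no nonzero holomorphic vector fields.
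\end{lem}

\begin{proof}
A holomorphic vector field descends through each blowup, and vanishes at each centre. On $\PP^1\times\PP^1$ it has the form $\xi(z)\partial_z+\eta(w)\partial_w$. Its first component vanishes at $z=0,1,\infty$, so it is zero. Its second component vanishes at $w=0,\infty$, so it is $cw\partial_w$ for a constant $c$. The second centre over $(0,0)$ corresponds to the cut of size $b_1$, which is adjacent to the vertical edge. So this centre is the tangent direction of the axis $\{z-w=0\}$. The flow of $cw\partial_w$ fixes that direction only if $c=0$.
\end{proof}

Take a metric given by Lemma \ref{ToricLem}, write it as the curvature of a Hermitian metric on $L_0$, and extend the latter smoothly to $\cL$. For small $\tau$ its curvature restricts to a K\"ahler form on $\cX_\tau$. In a smooth trivialisation of the family, the scalar curvature of this form converges uniformly to the original one as $\tau\to0$. Since $(\cX_\tau,\cL_\tau)\cong(X,L)$ for $\tau\neq0$, we obtain forms in $c_1(L)$ with $\sup|S-\Sb|$ arbitrarily small. By Donaldson's theorem \cite{Don05}, a test configuration with negative Donaldson-Futaki invariant would give a positive lower bound for $\|S-\Sb\|_{L^2}$. So $(X,L)$ is K-semistable, and (i) holds.

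The weights of $(\cX,\cL)$ are read off from the central fibre. After twisting the linearisation, and using the symmetry of $P$, they are the first coordinates of the points of $kP\cap\Z^2$. Hence $\nu$ is the image of $dx\,dy/|P|$ under $x$. For a rational piecewise linear convex function $h$ and divisible $k$ we have \cite{Don02}
\begin{equation*}
\sum_{m\in kP\cap\Z^2}h(m/k)=k^2\int_Ph\,dx\,dy+\frac k2\int_{\partial P}h\,d\sigma+O(1).
\end{equation*}
Applying this to $h=(\lambda-x)_+$ and to $h=1$ in \eqref{DFdef} gives
\begin{equation*}
\DF(\lambda)=\frac{\cD_1((\lambda-x)_+)}{|P|} .
\end{equation*}
By Proposition \ref{PolygonProp} (iii) this vanishes on $I=(-T,T)$. On this interval $\nu$ has constant density $2/|P|$, and
\begin{equation*}
\nu(I)=\frac{4T}{|P|}\geq\frac T{T+1}\geq\theta .
\end{equation*}
So (ii) follows from Theorem \ref{LossThm}, and (iii) from Corollary \ref{EigenCor}.

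When $n>2$, we multiply $(X,L)$ and $(\cX,\cL)$ by $n-2$ canonically polarised curves of genus $2$. The product has no holomorphic vector fields, and (i) holds by taking products with hyperbolic metrics. For each $k$ the multiplicities of all the weights are multiplied by the same factor, so $\nu$ and $\DF(\lambda)$ are unchanged. This completes the proof of Theorem \ref{MainThm}.

\section{Canonical paths}\label{PathSec}

Finally we prove Theorem \ref{PathThm}. Fix a reference form in $c_1(L)$, and let $d_1$ be the distance on the space of smooth K\"ahler potentials defined by the norm $V^{-1}\int_X|\dot v|\,\omega_v^n$. If $\xi$ is the initial tangent of the weak geodesic from $u$ to $v$, then by \cite{Darvas} and \cite{BB} respectively
\begin{equation*}
d_1(u,v)=\frac1V\int_X|\xi|\,\omega_u^n,\qquad M(v)-M(u)\geq-\frac1V\int_X\xi\,(S(\omega_u)-\Sb)\,\omega_u^n .
\end{equation*}
Choosing $u$ as in Theorem \ref{MainThm} (i), we find for each $\varepsilon>0$ a constant $C_\varepsilon$ such that
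\begin{equation}\label{sublinear}
M(v)\geq-\varepsilon\,d_1(0,v)-C_\varepsilon\qquad\text{for all }v .
\end{equation}

For the continuity path take $\chi$ as reference form. Then \eqref{path} is the Euler-Lagrange equation of the twisted K-energy $sM+(1-s)(\mathrm I-\mathrm J)$, where $\mathrm I,\mathrm J$ are Aubin's functionals. On potentials with $E(v)=0$ we have $(\mathrm I-\mathrm J)(v)\geq c\,d_1(0,v)-C$, for some $c>0$ \cite{Darvas}. By \eqref{sublinear}, the twisted K-energy satisfies an estimate of the same form for each $0<s<1$. Chen and Cheng proved that, for a smooth semipositive twisting form, such an estimate implies the existence of a smooth critical point (\cite{CC}, Section 4). So \eqref{path} is solvable. The function $\tr_{\omega_s}\chi$ is positive with average $n$, hence
\begin{equation*}
\delta(\omega_s)\leq\frac{2n(1-s)}s .
\end{equation*}
Thus Theorem \ref{MainThm} (ii) applies as $s\to1$.

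Now let $v_t$ solve the Calabi flow $\dot v_t=S(\omega_{v_t})-\Sb$ on $[0,\infty)$. Let $e(t)$ be the norm of $S(\omega_{v_t})-\Sb$ in $L^2(\omega^n_{v_t}/V)$. This is nonincreasing \cite{Calabi}; suppose that its limit $e_\infty$ is positive. Then $\ell(t)=\int_0^te$ tends to infinity, and
\begin{equation*}
d_1(v_0,v_t)\leq\ell(t),\qquad M(v_t)-M(v_0)=-\int_0^te^2\leq-e_\infty\,\ell(t).
\end{equation*}
This contradicts \eqref{sublinear} with $\varepsilon=e_\infty/2$. So $\delta(\omega_{v_t})\leq e(t)\to0$, and Theorem \ref{MainThm} (ii) applies again. This completes the proof of Theorem \ref{PathThm}.

\end{document}
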